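\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\Z}{\mathbb{Z}}
\allowdisplaybreaks

\begin{document}

\title{Relative entropy production, time reversal, and the stationary measures of the stochastic Ising model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns attractive stochastic Ising models with bounded interactions of finite range. We prove that on $\Z^3$ every stationary measure is a Gibbs measure. This answers a classical question for the Glauber dynamics of the three-dimensional Ising model, at all temperatures and without assuming translation invariance. We also show that, from any initial distribution, the law of the process spends at most a fraction $O(1/\log T)$ of the time interval $[0,T]$ outside a given neighbourhood of the Gibbs measures. The proof combines an upper bound on the relative entropy production with a comparison principle for the control that generates the time-reversed process.
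\end{abstract}

\section{Introduction}
\label{sec-intro}

Markov processes with local updates serve both as models of lattice systems in contact with a heat bath and as algorithms for sampling them. The basic example is the stochastic Ising model \cite{Glauber,Liggett}. Its rates obey detailed balance, so every Gibbs measure is stationary. In infinite volume the converse is not clear, because a stationary state might be kept out of equilibrium by free energy that flows in from infinity. Holley \cite{Holley} excluded this for translation invariant measures. Holley and Stroock \cite{HS} excluded it for all measures in dimensions one and two. For $d\ge3$ the question is Problem IV.7.1 in Liggett's book \cite{Liggett}. It was singled out in \cite{EFS} as unsolved even for the nearest-neighbour Ising model, and it appears again in the list \cite{LiggettOpen}.

In this paper we answer the question in dimension three for the Ising model, and more generally for all attractive models. We first describe the setting and summarize the results.

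Let $\Omega=\{-1,1\}^{\Z^d}$, and let $\eta^x$ be the configuration $\eta\in\Omega$ with the spin at $x$ flipped. We consider the formal Hamiltonian $H(\eta)=-\sum_AJ_A\eta_A$, where $A$ runs over finite subsets of $\Z^d$ and $\eta_A=\prod_{x\in A}\eta_x$. The dynamics (forward process) has the generator
\begin{equation}
\mathcal Lu(\eta)=\sum_{x\in\Z^d}c_x(\eta)\big(u(\eta^x)-u(\eta)\big).
\label{generator}
\end{equation}
Distances are measured in the maximum norm $|\cdot|$. We make the following assumptions throughout.
\begin{itemize}
\item[(A1)] \emph{Bounded, finite range.} There are an integer $r\ge1$ and constants $0<c_-\le c_+$ such that $c_-\le c_x\le c_+$ and $c_x$ depends only on the spins within distance $r$ of $x$. Moreover $\sup_A|J_A|<\infty$, and $J_A=0$ when $\operatorname{diam}A>r$.
\item[(A2)] \emph{Detailed balance.} The function $c_x(\eta)\exp\big(\sum_{A\ni x}J_A\eta_A\big)$ does not depend on $\eta_x$.
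\item[(A3)] \emph{Attractiveness.} If $x\ne z$ and $\eta_x=\eta_z$, then $c_z(\eta)\le c_z(\eta^x)$.
\end{itemize}
These hold for the heat-bath and Metropolis dynamics of the Ising ferromagnet (Example~\ref{example-ising}). No translation invariance is required. We write $P_t$ for the semigroup, $\nu_t=\nu_0P_t$ for the law at time $t$, and $\mathcal G$ for the set of Gibbs measures of $H$.

Our first result (Theorem~\ref{thm-entropy}) bounds the entropy production in the box $\Lambda_n=\{|x|\le n\}$. The time reversal of the process in this box is the forward process modified by a feedback control. We denote by $E_n(\nu)$ the quadratic cost of this control; see \eqref{def-E}. The formula for the relative entropy production rate gives
\begin{equation}
\frac1T\int_0^TE_n(\nu_t)\,dt\le C\Big(n^{d-2}+\frac{n^d}{T}\Big).
\label{intro-upper}
\end{equation}

Our second result (Theorem~\ref{thm-comparison}) says that the control at a site is dominated by the control at an earlier time, weighted by the influences of the earlier spins on that site. The squares of these influences are integrable in time. This leads to a lower bound on the entropy production, valid in every dimension (Theorem~\ref{thm-lower}):
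\begin{equation}
\nu\ \text{stationary and not Gibbs}\quad\Longrightarrow\quad\sum_{n\ge1}\frac1{1+E_n(\nu)}<\infty .
\label{intro-lower}
\end{equation}

For a stationary measure in dimension three, \eqref{intro-upper} gives $E_n(\nu)\le Cn$, so the series in \eqref{intro-lower} diverges. This proves our main result (Theorem~\ref{thm-main}): \emph{under \textup{(A1)--(A3)}, every stationary measure on $\Z^3$ is a Gibbs measure.} The same theorem gives a quantitative statement for arbitrary initial laws. We do not settle the question for $d\ge4$, and we make no claim without (A3).

We now turn to earlier work. The free energy method of \cite{Holley} has been extended to more general and to non-reversible dynamics in \cite{HiguchiShiga,Kunsch,JK}, for translation invariant measures. The theorem of \cite{HS} has analogues for interacting diffusions \cite{Fritz,BRW}. Jahnel and K\"oppl \cite{JKoppl} strengthened it by excluding time-periodic laws. They work in dimensions one and two and point out that the method breaks down for $d\ge3$. When the Gibbs measure of an attractive model is unique, the dynamics is ergodic \cite[Chapter IV]{Liggett}. For the Ising model the open case is therefore that of phase coexistence. There one cannot reduce to translation invariant measures, since on $\Z^3$ even the Gibbs measures need not be translation invariant \cite{Dobrushin}.

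Our starting point is the work of Zhang \cite{Zhang} on time-inhomogeneous diffusions. There the production rate of the entropy relative to a Gibbs measure that is not invariant is written as a work term minus a Fisher information. A time reversal is then identified with a controlled forward process, whose control is the logarithmic gradient of the solution of a linear equation. We use both ideas for jump processes, with the exterior of a box playing the role of the external driving. The estimate \eqref{intro-upper} is a quantitative form of the argument in \cite{HS}, and we do not regard it as new; see \cite{GS} for the same growth rate in deterministic gradient systems. For continuous ferromagnetic spins, the linear equation satisfied by gradients is known to preserve positivity \cite{HelfferSjostrand}. Related tools are the domination of semigroups \cite{HSU}, weighted Hodge Laplacians on cell complexes \cite{Forman}, and intertwinings for birth and death processes \cite{CJ}.

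To the best of our knowledge, the new points are the following. First, we construct for every attractive reversible spin system a positive semigroup that governs both the gradients of observables and the probability currents (Lemma~\ref{lemma-K}). Second, we use it to obtain the lower bound \eqref{intro-lower}. The argument of \cite{HS} has to show directly that the entropy production vanishes. With \eqref{intro-lower}, it is enough to know that it grows at most linearly.

Section~\ref{sec-model} introduces the forward and reverse processes and proves the entropy estimate and the comparison principle. Section~\ref{sec-stationary} applies them to stationary measures and to the long-time behaviour. Two standard estimates for the semigroup are proved in Appendix~\ref{app-semigroup}.

We end this section with notation. We write $\nu(u)=\int u\,d\nu$, and $\|\cdot\|$ for the supremum norm. A function is local if it depends on finitely many spins. Let $\eta^{x,\pm}$ be $\eta$ with the spin at $x$ set to $\pm1$, and put
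\[
\nabla_xu(\eta)=u(\eta^{x,+})-u(\eta^{x,-}),\qquad \psi_x(\eta)=-\eta_xc_x(\eta).
\]
Since $u(\eta^x)-u(\eta)=-\eta_x\nabla_xu(\eta)$, we have $\mathcal L=\sum_x\psi_x\nabla_x$. We also set $\Gamma(u)=\sum_xc_x(\nabla_xu)^2$. Define the class of test functions
\[
\mathcal T=\big\{\psi_xF:\ x\in\Z^d,\ F\text{ local and independent of }\eta_x,\ \|F\|\le1\big\}.
\]
We use the standard fact \cite[Section IV.2]{Liggett} that, for a probability measure $\nu$ on $\Omega$,
\begin{equation}
\nu\in\mathcal G\iff\nu\text{ is reversible}\iff\nu(g)=0\ \text{ for all }g\in\mathcal T.
\label{gibbs-criterion}
\end{equation}
Constants $C,C_1,C_2$ depend only on $d$, $r$, $c_\pm$ and $\sup_A|J_A|$. Constants $C_g$ may also depend on $g\in\mathcal T$. None of them depends on the initial law.

\section{Attractive stochastic Ising models}
\label{sec-model}

We introduce the control of the reverse process in Section~\ref{subsec-processes} and bound its cost in Section~\ref{subsec-entropy}. In Section~\ref{subsec-connection} we compare it with the influences in the forward process. Assumption (A3) is used only in that last step.

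\subsection{Forward and reverse processes}
\label{subsec-processes}

Let $\mathcal F_n$ be the space of functions of the spins in $\Lambda_n$. Fix a probability measure $\nu$ and a site $x\in\Lambda_n$. For a configuration $\xi$ on $\Lambda_n\setminus\{x\}$, let
\begin{equation}
\varphi_x^\pm(\xi)=\nu\big(c_x\mathbf 1\{\eta_x=\pm1,\ \eta=\xi\text{ on }\Lambda_n\setminus\{x\}\}\big),\qquad
v_x^n=\frac{\varphi_x^--\varphi_x^+}{\varphi_x^-+\varphi_x^+},
\label{def-v}
\end{equation}
with $0/0=0$. Thus $\varphi_x^-$ and $\varphi_x^+$ are the probability fluxes of upward and downward flips at $x$. We view $v_x^n$ as an element of $\mathcal F_n$ that is independent of $\eta_x$, and define
\begin{equation}
\sigma_x^n(\nu)=\nu\big(c_x(v_x^n)^2\big),\qquad E_n(\nu)=\sum_{x\in\Lambda_n}\sigma_x^n(\nu).
\label{def-E}
\end{equation}

\begin{lemma}
\label{lemma-v}
For every $G\in\mathcal F_n$ that is independent of $\eta_x$,
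\begin{equation}
\nu(\psi_xG)=\nu(c_xv_x^nG).
\label{v-identity}
\end{equation}
Moreover, $\sigma_x^n\le c_+$, and $\sigma_x^n$ is nondecreasing in $n$. In particular, for $n\ge r$,
\begin{equation}
\sum_{x\in\Lambda_n\setminus\Lambda_{n-r}}\sigma_x^n\le E_n-E_{n-r}.
\label{shell}
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{v-identity} equal $\sum_\xi(\varphi_x^--\varphi_x^+)(\xi)\,G(\xi)$. It follows that $\sigma_x^n$ is the maximum of $2\nu(\psi_xG)-\nu(c_xG^2)$ over all such $G$. This maximum is nondecreasing in $n$, which gives \eqref{shell}. Finally, $|v_x^n|\le1$.
\end{proof}

For $\nu=\nu_t$, let $\rho_t$ be the marginal of $\nu_t$ on $\Lambda_n$. Write $\rho^\pm(\xi)$ for the weights of the two extensions of $\xi$ to $\Lambda_n$. For $\zeta\in\{-1,1\}^{\Lambda_n}$, the forward equation reads
\begin{equation}
\frac{d}{dt}\rho_t(\zeta)=\sum_{x\in\Lambda_n}\zeta_x\big(\varphi_x^--\varphi_x^+\big)(\zeta).
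\label{forward-eq}
\end{equation}
The right side is at least $-c_+|\Lambda_n|\rho_t(\zeta)+c_-\sum_x\rho_t(\zeta^x)$. By induction on the Hamming distance to the support of $\rho_0$, we get $\rho_t>0$ for $t>0$. Hence the averaged rates $\bar c_x^{\,\pm}=\varphi_x^\pm/\rho^\pm$ are well defined and lie in $[c_-,c_+]$, and $|v_x^n|<1$.

\begin{remark}
\label{rmk-reversal}
By \eqref{forward-eq}, $\rho_t$ is the law of a time-inhomogeneous chain with rates $\bar c_x$. The time reversal of this chain flips an upward spin at rate $\varphi_x^-/\rho^+$ and a downward spin at rate $\varphi_x^+/\rho^-$. These rates equal
\[
\bar c_x(\zeta)\exp\big(2\zeta_x\artanh v_x^n(\zeta)\big).
\]
So the reverse process is the forward process under a feedback control parametrized by $v^n$, as for the diffusions in \cite{Zhang}.
\end{remark}

We also need the dynamics in which only the spins in $\Lambda_{n-r}$ are updated. For $n\ge r$, let
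\[
\mathcal L_n=\sum_{x\in\Lambda_{n-r}}\psi_x\nabla_x,\qquad P_s^n=e^{s\mathcal L_n}.
\]
By (A1), these operators map $\mathcal F_n$ into itself. Put
\[
V=c_+(2r+1)^de^r,\qquad N(u)=\sum_ze^{|z|}\|\nabla_zu\|.
\]
The following estimates are proved in Appendix~\ref{app-semigroup}.

\begin{lemma}
\label{lemma-semigroup}
Let $u$ be a local function. For all $s,t\ge0$, all $n\ge r$ and every initial law,
\begin{gather}
\|P_su-P_s^nu\|\le N(u)\,e^{Vs-n},
\label{finite-speed}\\
\int_0^t\nu_{t-s}\big(\Gamma(P_su)\big)\,ds\le\|u\|^2.
\label{energy}
\end{gather}
\end{lemma}

\subsection{Relative entropy estimate}
\label{subsec-entropy}

Let $\mu_n$ be the probability measure on $\{-1,1\}^{\Lambda_n}$ proportional to $\exp(\sum_{A\subset\Lambda_n}J_A\zeta_A)$. It is not invariant for \eqref{forward-eq}, because of the spins outside the box. We study the relative entropy
\[
\mathcal R_n(t)=\sum_\zeta\rho_t(\zeta)\ln\frac{\rho_t(\zeta)}{\mu_n(\zeta)}.
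\]
It is continuous in $t\ge0$, and $0\le\mathcal R_n\le-\ln\min\mu_n\le Cn^d$ for $n\ge1$. Its production rate is a work term, located at the boundary, minus a dissipation term.

\begin{prop}
\label{prop-rate}
For $n\ge r$ and $t>0$,
\begin{equation}
\frac{d\mathcal R_n}{dt}=\sum_{x\in\Lambda_n\setminus\Lambda_{n-r}}\nu_t\big(c_xv_x^nB_x\big)-2\sum_{x\in\Lambda_n}\nu_t\big(c_xv_x^n\artanh v_x^n\big),
\label{rate}
\end{equation}
where $B_x=\ln\dfrac{\bar c_x^{\,-}\mu_n^-}{\bar c_x^{\,+}\mu_n^+}$ satisfies $|B_x|\le C$.
\end{prop}

\begin{proof}
Let $h=\rho_t/\mu_n$. By \eqref{forward-eq},
\[
\frac{d\mathcal R_n}{dt}=\sum_{x\in\Lambda_n}\sum_\xi(\varphi_x^--\varphi_x^+)\ln\frac{h^+}{h^-}.
\]
Since $h^\pm=\varphi_x^\pm/(\bar c_x^{\,\pm}\mu_n^\pm)$, we have
\[
\ln\frac{h^+}{h^-}=B_x-\ln\frac{\varphi_x^-}{\varphi_x^+}=B_x-2\artanh v_x^n.
\]
The bound on $B_x$ follows from (A1). If $x\in\Lambda_{n-r}$, then $\bar c_x=c_x$, and every set $A\ni x$ with $J_A\ne0$ lies in $\Lambda_n$. In this case (A2) gives $B_x=0$. The formula now follows from \eqref{v-identity}.
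\end{proof}

\begin{thm}
\label{thm-entropy}
For every initial law, all $m\ge1$ and all $T>0$,
\begin{equation}
\frac1T\int_0^TE_m(\nu_t)\,dt\le C\Big(m^{d-2}+\frac{m^d}{T}\Big).
\label{upper}
\end{equation}
In particular, $E_m(\nu)\le Cm^{d-2}$ for every stationary measure $\nu$.
\end{thm}

\begin{proof}
Let $e_n=T^{-1}\int_0^TE_n(\nu_t)\,dt$, which is nondecreasing in $n$. The last sum in \eqref{rate} is at least $E_n(\nu_t)$, because $v\artanh v\ge v^2$. Each term of the first sum is at most $C\sqrt{\sigma_x^n}$, and there are at most $Cn^{d-1}$ terms. We integrate over $[0,T]$ and use \eqref{shell} and the Cauchy--Schwarz inequality. This gives
\begin{equation}
2e_n\le C_1\frac{n^d}{T}+C_2\,n^{(d-1)/2}\,(e_n-e_{n-r})^{1/2},\qquad n\ge r.
\label{recursion}
\end{equation}

For $m<r$, the bound \eqref{upper} follows from $\sigma_x^m\le c_+$. It also holds if $e_m\le C_1(2m)^d/T$. Suppose therefore that $m\ge r$ and $e_m>C_1(2m)^d/T$. For $m+r\le n\le2m$, the first term on the right of \eqref{recursion} is then at most $e_n$. Hence
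\[
\frac1{e_{n-r}}-\frac1{e_n}\ge\frac{e_n-e_{n-r}}{e_n^2}\ge\frac{1}{C_2^2(2m)^{d-1}}.
\]
Sum over $n=m+kr$ with $1\le k\le\lfloor m/r\rfloor$. There are at least $m/(2r)$ such values, so $1/e_m\ge m^{2-d}/C$. This proves \eqref{upper}. For a stationary measure, let $T\to\infty$.
\end{proof}

\subsection{Connection between the control of the reverse process and the influences in the forward process}
\label{subsec-connection}

For the function $f_x=\mathbf 1\{\eta_x=1\}$, the gradient $\nabla_yP_s^nf_x$ is the influence of the initial spin at $y$ on the spin at $x$ at time $s$. We will show that influences and probability currents are governed by the same positive semigroup. We begin with a consequence of detailed balance and attractiveness.

\begin{lemma}
\label{lemma-tau}
For all sites $x\ne z$ there is a function $\tau_{xz}>0$ that is independent of $\eta_x$, depends only on the spins within distance $r$ of $\{x,z\}$, and satisfies
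\begin{equation}
c_x\tau_{xz}=c_z\tau_{zx},\qquad \eta_x\eta_z(\tau_{xz}-c_z)\ge0 .
\label{tau}
\end{equation}
\end{lemma}

\begin{proof}
Let $H_{xz}=-\sum_{A\cap\{x,z\}\ne\emptyset}J_A\eta_A$ and $w=e^{-H_{xz}}c_xc_z$. By (A2), $e^{-H_{xz}}c_x$ is independent of $\eta_x$, and $e^{-H_{xz}}c_z$ is independent of $\eta_z$. Together with (A3), this shows that
\begin{equation}
w(\eta)\le w(\eta^x)\quad\text{and}\quad w(\eta)\le w(\eta^z)\qquad\text{whenever }\eta_x=\eta_z.
\label{w-order}
\end{equation}

Let $W(\eta)$ be the larger of the two values of $w$ obtained by setting $(\eta_x,\eta_z)$ equal to $(1,1)$ and to $(-1,-1)$. Then $W$ is independent of $\eta_x$ and $\eta_z$, and $W\ge w$ when $\eta_x=\eta_z$. A configuration with $\eta_x\ne\eta_z$ is obtained from each of these two configurations by one flip. So \eqref{w-order} gives $W\le w$ when $\eta_x\ne\eta_z$.

Define $\tau_{xz}=We^{H_{xz}}/c_x$. It is independent of $\eta_x$, and $c_x\tau_{xz}=We^{H_{xz}}$ is symmetric in $x$ and $z$. The inequality in \eqref{tau} follows from $\tau_{xz}/c_z=W/w$.
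\end{proof}

Fix $n\ge r$ and write $\Lambda=\Lambda_{n-r}$. By a \emph{vector field} we mean a family $\omega=(\omega_x)_{x\in\Lambda}$, where $\omega_x\in\mathcal F_n$ is independent of $\eta_x$. Vector fields form a finite-dimensional space, ordered componentwise and pointwise. For $u\in\mathcal F_n$, the gradient $\nabla u=(\nabla_xu)_{x\in\Lambda}$ is a vector field. Define
\begin{equation}
D\omega=\sum_{x\in\Lambda}\psi_x\omega_x,\qquad
(\mathcal K\omega)_x=\nabla_x(D\omega)-\sum_{z\in\Lambda\setminus\{x\}}\eta_z\tau_{xz}\big(\nabla_z\omega_x-\nabla_x\omega_z\big).
\label{def-K}
\end{equation}
Then $\mathcal L_n=D\nabla$. Each term of $(\mathcal K\omega)_x$ belongs to $\mathcal F_n$ and is independent of $\eta_x$, so $\mathcal K$ maps vector fields to vector fields.

\begin{lemma}
\label{lemma-K}
For $s\ge0$, the operator $K_s=e^{s\mathcal K}$ maps nonnegative vector fields to nonnegative vector fields. Moreover,
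\begin{equation}
K_s\nabla=\nabla P_s^n,\qquad DK_s=P_s^nD.
\label{intertwining}
\end{equation}
\end{lemma}

\begin{proof}
If $\omega=\nabla u$, the sum in \eqref{def-K} vanishes, because $\nabla_z\nabla_x=\nabla_x\nabla_z$. Hence $\mathcal K\nabla=\nabla\mathcal L_n$. For general $\omega$,
\[
D\mathcal K\omega=\mathcal L_nD\omega+\sum_{x\ne z}\eta_x\eta_z\,c_x\tau_{xz}\big(\nabla_z\omega_x-\nabla_x\omega_z\big).
\]
By \eqref{tau}, the summand is antisymmetric in $(x,z)$. Hence $D\mathcal K=\mathcal L_nD$. Exponentiating these two identities gives \eqref{intertwining}.

To prove positivity, we expand \eqref{def-K}. First,
\[
\nabla_x(\psi_x\omega_x)=-\big(c_x(\eta)+c_x(\eta^x)\big)\omega_x,\qquad
-\eta_z\tau_{xz}\nabla_z\omega_x=\tau_{xz}\big(\omega_x(\eta^z)-\omega_x(\eta)\big).
\]
Next, let $z\ne x$. Since $\eta_z\tau_{xz}$ is independent of $\eta_x$, the terms containing $\omega_z$ combine to
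\[
\nabla_x(\psi_z\omega_z)+\eta_z\tau_{xz}\nabla_x\omega_z
=\nabla_x\big[\eta_z(\tau_{xz}-c_z)\omega_z\big]
=\sum_{\epsilon=\pm}\big[\eta_x\eta_z(\tau_{xz}-c_z)\omega_z\big](\eta^{x,\epsilon}).
\]
By \eqref{tau}, the coefficient of $\omega_z$ in the last sum equals $|\tau_{xz}-c_z|$. Therefore
\begin{align*}
(\mathcal K\omega)_x(\eta)={}&-\big(c_x(\eta)+c_x(\eta^x)\big)\omega_x(\eta)
+\sum_{z\in\Lambda\setminus\{x\}}\tau_{xz}(\eta)\big(\omega_x(\eta^z)-\omega_x(\eta)\big)\\
&+\sum_{z\in\Lambda\setminus\{x\}}\sum_{\epsilon=\pm}\big[\,|\tau_{xz}-c_z|\,\omega_z\big](\eta^{x,\epsilon}).
\end{align*}
Thus $\mathcal K+aI$ preserves nonnegativity when $a$ is large. So does $K_s=e^{-as}e^{s(\mathcal K+aI)}$.
\end{proof}

We can now state the comparison principle.

\begin{thm}
\label{thm-comparison}
Let $g=\psi_xF\in\mathcal T$, and let $n\ge r$ be such that $x\in\Lambda_{n-r}$ and $F\in\mathcal F_n$. Let $\nu$ be any probability measure, with control $v^n$ defined by \eqref{def-v}. Then, for all $s\ge0$,
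\begin{equation}
|\nu(P_s^ng)|\le\sum_{y\in\Lambda_{n-r}}\nu\big(c_y\,|v_y^n|\,\nabla_yP_s^nf_x\big)
\le E_n(\nu)^{1/2}\,\nu\Big(\sum_{y\in\Lambda_{n-r}}c_y\big(\nabla_yP_s^nf_x\big)^2\Big)^{1/2}.
\label{comparison}
\end{equation}
\end{thm}

\begin{proof}
Let $\omega$ be the vector field with $\omega_x=F$ and $\omega_y=0$ for $y\ne x$. Then $g=D\omega$. The gradient $\nabla f_x$ has component $1$ at $x$ and $0$ elsewhere, so $-\nabla f_x\le\omega\le\nabla f_x$. By Lemma~\ref{lemma-K},
\[
|(K_s\omega)_y|\le(K_s\nabla f_x)_y=\nabla_yP_s^nf_x,\qquad y\in\Lambda_{n-r}.
\]
On the other hand, \eqref{intertwining} and \eqref{v-identity} give
\[
\nu(P_s^ng)=\nu(DK_s\omega)=\sum_{y\in\Lambda_{n-r}}\nu\big(c_yv_y^n(K_s\omega)_y\big).
\]
This proves the first inequality. The second is the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
\label{rmk-brownian}
The following computation for Brownian dynamics motivates Lemma~\ref{lemma-K}; it is not used in the proofs. For the generator $L=\Delta-\nabla U\cdot\nabla$, the density $h$ relative to $e^{-U}$ solves $\partial_th=Lh$. The time reversal is the forward process with the additional drift $2\nabla\ln h$. Differentiating in space gives $\partial_t\nabla h=L\nabla h-(\nabla^2U)\nabla h$, and the gradient of an evolved observable solves the same system. For a ferromagnet, the off-diagonal entries of $-\nabla^2U$ are nonnegative, so this system preserves positivity. For jump processes the corresponding system is not unique. Lemma~\ref{lemma-tau} selects one that is positive and satisfies both identities in \eqref{intertwining}.
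\end{remark}

\section{Stationary measures and long-time behaviour}
\label{sec-stationary}

We first derive a lower bound on the entropy production that holds in every dimension. We then combine it with Theorem~\ref{thm-entropy} in dimension three.

\subsection{Lower bound on the entropy production}
\label{subsec-lower}

For $s>0$, let $n(s)=\lceil2Vs\rceil$. The next theorem shows that a violation of detailed balance at time $t$ requires a large entropy production in the backward light cone.

\begin{thm}
\label{thm-lower}
Let $d\ge1$ and $g\in\mathcal T$. For every initial law and all $t>0$,
\begin{equation}
\nu_t(g)^2\int_0^t\frac{ds}{1+E_{n(s)}(\nu_{t-s})}\le C_g .
\label{lower}
\end{equation}
In particular, a stationary measure $\nu$ with $\sum_{n\ge1}(1+E_n(\nu))^{-1}=\infty$ is a Gibbs measure.
\end{thm}

\begin{proof}
Write $g=\psi_xF$. Choose $s_0>0$, depending on $g$, such that $n=n(s)$ satisfies the hypotheses of Theorem~\ref{thm-comparison} for all $s\ge s_0$. Since $\|g\|\le c_+$, the range $s\le s_0$ contributes at most $c_+^2s_0$ to the left side of \eqref{lower}.

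Let $s_0\le s\le t$ and $n=n(s)$. By \eqref{finite-speed},
\[
\|P_sg-P_s^ng\|\le N(g)e^{-Vs},\qquad\|P_sf_x-P_s^nf_x\|\le N(f_x)e^{-Vs}.
\]
The second bound implies that
\[
\sum_{y\in\Lambda_{n-r}}c_y\big(\nabla_yP_s^nf_x\big)^2\le2\Gamma(P_sf_x)+C_g(1+s)^de^{-2Vs}.
\]
We have $\nu_t(g)=\nu_{t-s}(P_sg)$. Applying Theorem~\ref{thm-comparison} to $\nu_{t-s}$, we obtain
\[
|\nu_t(g)|\le N(g)e^{-Vs}+E_n(\nu_{t-s})^{1/2}\Big(2\nu_{t-s}\big(\Gamma(P_sf_x)\big)+C_g(1+s)^de^{-2Vs}\Big)^{1/2}.
\]
The inequality $(a+\sqrt{Eb})^2\le(1+E)(a^2+b)$ then gives
\[
\frac{\nu_t(g)^2}{1+E_{n(s)}(\nu_{t-s})}\le2\nu_{t-s}\big(\Gamma(P_sf_x)\big)+C_g(1+s)^de^{-2Vs}.
\]
Integrating over $s\in[s_0,t]$ and using \eqref{energy} proves \eqref{lower}.

If $\nu$ is stationary, we let $t\to\infty$ in \eqref{lower}. This gives
\[
\nu(g)^2\sum_{n\ge1}\frac1{1+E_n(\nu)}\le2VC_g .
\]
If the series diverges, then $\nu(g)=0$ for all $g\in\mathcal T$, and $\nu\in\mathcal G$ by \eqref{gibbs-criterion}.
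\end{proof}

\subsection{Dimension three}
\label{subsec-three}

\begin{thm}
\label{thm-main}
Assume \textup{(A1)--(A3)}, and let $d\le3$.
\begin{enumerate}
\item The stationary measures of \eqref{generator} are exactly the Gibbs measures. In particular, every stationary measure is reversible.
\item For every $g\in\mathcal T$, every initial law and all $T\ge2$,
\begin{equation}
\frac1T\int_0^T\nu_t(g)^2\,dt\le\frac{C_g}{\ln T}.
\label{time-average}
\end{equation}
\item For every weakly open set $\mathcal U\supset\mathcal G$ of probability measures, there is a constant $C_{\mathcal U}$ such that, for every initial law and all $T\ge2$,
\[
\frac1T\int_0^T\mathbf 1\{\nu_t\notin\mathcal U\}\,dt\le\frac{C_{\mathcal U}}{\ln T}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
\begin{enumerate}
\item Gibbs measures are reversible by \eqref{gibbs-criterion}, and hence stationary. Conversely, let $\nu$ be stationary. Theorem~\ref{thm-entropy} gives $E_n(\nu)\le Cn$. So $\sum_n(1+E_n(\nu))^{-1}=\infty$, and $\nu\in\mathcal G$ by Theorem~\ref{thm-lower}.

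\item Let $S=\sqrt T$ and $t\in[S,T]$. By the Cauchy--Schwarz inequality,
\[
(\ln S)^2\le\int_1^S\frac{ds}{1+E_{n(s)}(\nu_{t-s})}\ \int_1^S\frac{1+E_{n(s)}(\nu_{t-s})}{s^2}\,ds .
\]
Together with \eqref{lower}, this yields
\begin{equation}
\nu_t(g)^2\le\frac{C_g}{(\ln S)^2}\int_1^S\frac{1+E_{n(s)}(\nu_{t-s})}{s^2}\,ds .
\label{pointwise}
\end{equation}
For $1\le s\le S$ we have $n(s)\le Cs$ and $s^2\le T$. Hence Theorem~\ref{thm-entropy} gives
\[
\int_S^T\big(1+E_{n(s)}(\nu_{t-s})\big)\,dt\le T+C(Ts+s^3)\le CTs .
\]
Integrating \eqref{pointwise} over $t$, we find $\int_S^T\nu_t(g)^2\,dt\le C_gT/\ln S$. The interval $[0,S]$ contributes at most $c_+^2\sqrt T$. This proves \eqref{time-average}.

\item The set of probability measures outside $\mathcal U$ is compact. By \eqref{gibbs-criterion}, it is covered by the open sets $\{\nu:\nu(g)\ne0\}$, $g\in\mathcal T$. So there are $g_1,\dots,g_k\in\mathcal T$ and $\delta>0$ such that $\sum_i\nu(g_i)^2\ge\delta$ for all $\nu\notin\mathcal U$. The claim follows from \eqref{time-average} and Markov's inequality.\qedhere
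\end{enumerate}
\end{proof}

\begin{example}[Ising models on $\Z^3$]
\label{example-ising}
Let $J_{\{x,y\}}\ge0$ be bounded couplings of finite range, and let $J_{\{x\}}$ be bounded fields of arbitrary sign. Put $m_x=J_{\{x\}}+\sum_{y\ne x}J_{\{x,y\}}\eta_y$. The heat-bath rates $c_x=(1+e^{2\eta_xm_x})^{-1}$ and the Metropolis rates $c_x=\min\{1,e^{-2\eta_xm_x}\}$ satisfy (A1) and (A2). They are nonincreasing functions of $\eta_xm_x$, so (A3) holds as well.

Theorem~\ref{thm-main} therefore covers the nearest-neighbour Ising model at every positive temperature and in every external field. It also covers every realization of the diluted ferromagnet, and of the random field model with bounded fields. Reversing the spins on the even sublattice shows that it covers the nearest-neighbour antiferromagnet in any uniform field.
\end{example}

\begin{remark}
\label{rmk-limits}
For $d\ge4$, Theorem~\ref{thm-lower} shows that a stationary measure is Gibbs whenever $E_n(\nu)=O(n\ln n)$. This includes all stationary measures with finite total entropy production. Theorem~\ref{thm-entropy} only gives $E_n(\nu)=O(n^{d-2})$, so the general question is not decided in these dimensions. In dimension three, we have not shown that $\nu_t$ approaches $\mathcal G$ along every sequence of times.
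\end{remark}

\appendix
\section{Semigroup estimates: Proof of Lemma~\ref{lemma-semigroup}}
\label{app-semigroup}

Let $\mathcal D$ be the algebra of continuous functions $u$ with $\sum_z\|\nabla_zu\|<\infty$. We use the following facts from \cite[Theorem I.3.9]{Liggett}. The space $\mathcal D$ lies in the domain of the generator, which is given on $\mathcal D$ by \eqref{generator}. It is preserved by $P_s$, and
\[
\|\nabla_zP_su\|\le\sum_y(e^{sM})_{zy}\|\nabla_yu\|,\qquad\text{where } M_{zy}=\|\nabla_zc_y\|\,\mathbf 1\{z\ne y\}.
\]
By (A1), $\sum_ze^{|z|}M_{zy}\le Ve^{|y|}$. Therefore
\begin{equation}
N(P_su)\le e^{Vs}N(u).
\label{weighted}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemma-semigroup}]
The operator $\mathcal L_n$ is bounded on continuous functions, so Duhamel's formula gives
\[
P_su-P_s^nu=\int_0^sP_{s-a}^n(\mathcal L-\mathcal L_n)P_au\,da .
\]
By \eqref{weighted}, the norm of the integrand is at most
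\[
c_+\sum_{|z|>n-r}\|\nabla_zP_au\|\le c_+e^{r-n}e^{Va}N(u).
\]
Since $c_+e^r\le V$, integration proves \eqref{finite-speed}.

Next, let $u_s=P_su$. Then $u_s^2\in\mathcal D$ and $\mathcal L(u_s^2)=2u_s\mathcal Lu_s+\Gamma(u_s)$. By \eqref{weighted}, the series defining $\Gamma(u_s)$ converges uniformly for $s$ in bounded intervals. Hence $\Gamma(u_s)$ is continuous in $s$, and
\[
\frac{d}{ds}\,\nu_0\big(P_{t-s}(u_s^2)\big)=\nu_{t-s}\big(2u_s\mathcal Lu_s-\mathcal L(u_s^2)\big)=-\nu_{t-s}\big(\Gamma(u_s)\big).
\]
The integral in \eqref{energy} thus equals $\nu_t(u^2)-\nu_0\big((P_tu)^2\big)$, which is at most $\|u\|^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRW} V. I. Bogachev, M. R\"ockner and F.-Y. Wang. Invariance implies Gibbsian: some new results. \emph{Comm. Math. Phys.} 248 (2004), 335--355.

\bibitem{CJ} D. Chafa\"{\i} and A. Joulin. Intertwining and commutation relations for birth--death processes. \emph{Bernoulli} 19 (2013), 1855--1879.

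\bibitem{Dobrushin} R. L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972), 582--600.

\bibitem{EFS} A. C. D. van Enter, R. Fern\'andez and A. D. Sokal. Regularity properties and pathologies of position-space renormalization-group transformations. \emph{J. Stat. Phys.} 72 (1993), 879--1167.

\bibitem{Forman} R. Forman. Bochner's method for cell complexes and combinatorial Ricci curvature. \emph{Discrete Comput. Geom.} 29 (2003), 323--374.

\bibitem{Fritz} J. Fritz. Stationary measures of stochastic gradient systems, infinite lattice models. \emph{Z. Wahrsch. Verw. Gebiete} 59 (1982), 479--490.

\bibitem{GS} Th. Gallay and S. Slijep\v{c}evi\'c. Energy flow in formally gradient partial differential equations on unbounded domains. \emph{J. Dynam. Differential Equations} 13 (2001), 757--789.

\bibitem{Glauber} R. J. Glauber. Time-dependent statistics of the Ising model. \emph{J. Math. Phys.} 4 (1963), 294--307.

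\bibitem{HelfferSjostrand} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74 (1994), 349--409.

\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock. Domination of semigroups and generalization of Kato's inequality. \emph{Duke Math. J.} 44 (1977), 893--904.

\bibitem{HiguchiShiga} Y. Higuchi and T. Shiga. Some results on Markov processes of infinite lattice spin systems. \emph{J. Math. Kyoto Univ.} 15 (1975), 211--229.

\bibitem{Holley} R. Holley. Free energy in a Markovian model of a lattice spin system. \emph{Comm. Math. Phys.} 23 (1971), 87--99.

\bibitem{HS} R. A. Holley and D. W. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55 (1977), 37--45.

\bibitem{JKoppl} B. Jahnel and J. K\"oppl. On the long-time behaviour of reversible interacting particle systems in one and two dimensions. arXiv:2303.10640.

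\bibitem{JK} B. Jahnel and C. K\"ulske. Attractor properties for irreversible and reversible interacting particle systems. \emph{Comm. Math. Phys.} 366 (2019), 139--172.

\bibitem{Kunsch} H. K\"unsch. Non reversible stationary measures for infinite interacting particle systems. \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984), 407--424.

\bibitem{Liggett} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985; reprinted 2005.

\bibitem{LiggettOpen} T. M. Liggett. Some open problems. October 2012. \texttt{www.math.ucla.edu/\~{}tml/open.pdf}.

\bibitem{Zhang} W. Zhang. Some new results on relative entropy production, time reversal, and optimal control of time-inhomogeneous diffusion processes. \emph{J. Math. Phys.} 62 (2021), 043302.

\end{thebibliography}

\end{document}
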